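# The Capacity Region of the Less Noisy Broadcast Channel Is Uncomputable, With or Without Secrecy

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper asks how far the *less noisy* order determines the limits of broadcasting under individual secrecy, joint secrecy, or no secrecy constraint. The main result is that no algorithm can approximate the capacity region of the four-receiver less noisy broadcast channel, even to within a fixed number of bits. This region, left open when Nair and Wang solved the three-receiver case, therefore has no computable single-letter characterization, and neither do its secrecy counterparts. For two receivers and a more noisy eavesdropper, the individual and joint secrecy capacity regions are determined whenever any one of the three less noisy relations is a degradation. A binary-input example shows that the formulas can fail otherwise.

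## I. Introduction

### A. Background

Many capacity theorems for the broadcast channel (BC) assume that the terminals are ordered by quality. For degraded receivers, superposition coding is optimal however many receivers there are [2]. Körner and Marton [3] weakened degradedness to the less noisy order and solved the two-receiver case. Nair and Wang [4] solved the three-receiver case. The case of four or more receivers is posed as an open problem in [4] and in [2, Ch. 5].

With an external eavesdropper, the same difficulty appears with only two receivers. Chen, Koyluoglu and Sezgin [1] studied *individual* secrecy, under which each message separately must be hidden. Their superposition scheme applies to less noisy receivers, but their converse needs a degradation. In both settings, the natural question is whether the less noisy order alone leads to a capacity formula.

### B. Contributions

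- For four or more less noisy receivers, the capacity region cannot be approximated by any algorithm (Theorem 3). By [4], four is the smallest number of receivers for which this can happen without secrecy.
- For two receivers and an eavesdropper:
  - Both secrecy capacity regions are characterized when any one of the three relations is a degradation (Theorem 1).
  - Without this condition, superposition coding can be strictly suboptimal, and so can the Marton-type region of [1] (Theorem 2).

### C. Related Work

For joint secrecy, Ekrem and Ulukus [5] treated degraded receivers with a more noisy eavesdropper. Benammar and Piantanida [6] treated two less noisy receivers with an eavesdropper degraded from the stronger one. Mansour, Schaefer and Boche [7] obtained the individual secrecy region of the fully degraded channel. Theorem 1 supplies the remaining two-receiver cases of the less noisy chain that contain a degradation.

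Without secrecy, Nair and Wang [4] also solved the *interleavable* less noisy channels. They noted that a chain with $Y_1\approx Y_2$ and $Y_3\approx Y_4$ need not be interleavable, and our channel has this shape. Superposition coding is known to fail for three more capable receivers [8], and Marton's coding for two general receivers [9]. Those results concern particular coding schemes. Undecidability is known for network coding on arbitrarily large networks [10] and for channels with memory [11].

We reduce from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick [12], [13]. The analysis uses the Efron–Stein decomposition [14], the convexity and $\chi^2$ forms of the less noisy order [15], [16], and a planar variant of the Friedgut–Kalai–Naor theorem [17]. Extra inputs that adjust a linear term were also used in [9].

### D. Notations and Organization

Logarithms are natural. For complex numbers, $\langle z,z'\rangle=\mathrm{Re}(z\bar z')$. For random variables, $\|z\|^2=\mathbb E|z|^2$. We put
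$$k(t)=\tfrac12\big[(1+t)\ln(1+t)+(1-t)\ln(1-t)\big]=\sum_{m\ge1}\frac{t^{2m}}{2m(2m-1)}.$$

Section II gives the model, Section III treats two receivers, and Section IV contains the main result. Section V concludes. The longer proofs are in the appendices.

## II. System Model

A discrete memoryless BC $p(y_1,\dots,y_K,z|x)$ carries independent uniform messages $M_1,\dots,M_K$. The encoder may randomize, and receiver $i$ must recover $M_i$ with vanishing error probability. *Individual secrecy* requires $I(M_i;Z^n)=o(n)$ for each $i$. *Joint secrecy* requires $I(M_1,\dots,M_K;Z^n)=o(n)$. For constant $Z$, both secrecy capacity regions equal the ordinary capacity region.

We write $Y\succeq Y'$ if $I(U;Y)\ge I(U;Y')$ whenever $U\to X\to(Y,Y')$. The BC is *less noisy* if $Y_1\succeq\dots\succeq Y_K\succeq Z$.

Two standard facts follow by exchanging the outputs one at a time [2], [4]. First, the order is preserved under conditioning and under products of channels. Second, with $U_i=(W,Y^{i-1},Y'^{\,n}_{i+1})$,
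$$I(X^n;Y^n|W)-I(X^n;Y'^n|W)=\sum_i\big[I(X_i;Y_i|U_i)-I(X_i;Y'_i|U_i)\big].\tag{1}$$

## III. A Special Instance: Two Receivers with an External Eavesdropper

**Theorem 1.** *Let $Y_1\succeq Y_2\succeq Z$. The nonnegative rate pairs satisfying*
$$\begin{aligned}R_2&\le I(U;Y_2)-I(U;Z),\\ R_1&\le I(X;Y_1|U)+I(U;Y_2)-I(X;Z),\\ R_1+R_2&\le I(X;Y_1|U)+I(U;Y_2)\end{aligned}\tag{2}$$
*for some $p(u,x)$ are achievable under individual secrecy. With $R_1+R_2$ on the left of the second line, they are achievable under joint secrecy. These are the capacity regions if at least one of $Y_1\succeq Y_2$, $Y_2\succeq Z$, $Y_1\succeq Z$ is a stochastic degradation.*

*Proof:* See Appendix A. ∎

*Remark:* In particular, the outer bound of [1, Theorem 8] is tight without the comparable-eavesdropper condition of [1, Theorem 9].

**Theorem 2.** *Let $X\in\{\pm1\}$. Let $Y_1$ reveal $X$ with probability $\delta^2$ and erase it otherwise. Let $Z$ be the output of a binary symmetric channel with crossover probability $(1-\delta)/2$. Let receiver 2 use one of these two channels, chosen by a fair coin that it sees.*

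*This BC is less noisy. For all small $\delta>0$, both regions of Theorem 1, and also the region of [1, Theorem 10], are strictly smaller than the corresponding capacity regions.*

*Proof:* See Appendix B. ∎

## IV. Less Noisy BC with Four Receivers

For positive weights $\boldsymbol\mu=(\mu_1,\dots,\mu_4)$, let $C_{\boldsymbol\mu}$ be the maximum of $\sum_i\mu_iR_i$ over the capacity region.

**Theorem 3.** *There is no algorithm that, given a four-receiver less noisy BC with rational transition probabilities and rational weights $\mu_i\in[\frac12,2]$, outputs $C_{\boldsymbol\mu}$ to within $1$. Moreover, no algorithm outputs, for every such input, a sequence of upper bounds converging to $C_{\boldsymbol\mu}$.*

*Remark:*

- The theorem excludes every characterization from which $C_{\boldsymbol\mu}$ can be computed. An example is superposition coding over blocks whose length is any computable function of the channel.
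- By adding constant outputs, it extends to every $K\ge4$ and to both secrecy capacity regions.

The rest of this section proves Theorem 3.

### A. Subgroup tests

Let $\mathcal S$ be a finite set and $\mathcal A=\mathcal S\cup\mathcal S^{-1}$. Let $\mathcal W$ be the set of words over $\mathcal A$ of length at most $\ell$, where $\ell\ge1$. A *test* is a function $\mathrm{acc}$ from subsets of $\mathcal W$ to $[0,1]\cap\mathbb Q$.

Choosing a permutation of $[1:n]$ for each element of $\mathcal S$ defines an action $i\mapsto iw$ of words. The *sofic value* of the test is
$$\mathrm{val}=\sup\ \frac1n\sum_{i=1}^n\mathrm{acc}\big(\{w\in\mathcal W:iw=i\}\big),$$
where the supremum is over all $n$ and all choices of permutations.

**Theorem 4** ([12], [13]). *No algorithm, given a test and a rational accuracy, approximates $\mathrm{val}$ to that accuracy.*

### B. Mixtures of probes

A *probe* is a channel with output in $\{\pm1\}$, specified by the mean $\varphi(X)$ of that output. A *mixture* applies probe $\varphi_m$ with probability $\lambda_m$, and outputs $m$ together with the result. With the remaining probability it outputs an erasure.

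The *reference law* of a mixture replaces the result by a fair sign. Under an input law $p$, the relative entropy of the output from the reference is
$$D(p)=\sum_m\lambda_m\,k(\mathbb E_p\varphi_m).$$
We specify a mixture by writing down this convex function. Since $I(U;Y)=\mathbb E D(p_{X|U})-D(p_X)$, we have $Y\succeq Y'$ whenever $D-D'$ is convex.

Now consider $N$ independent uses of a mixture, whose inputs have any joint law with a variable $W$. We use the following notation:

- $\mathbb D(Y|W)$ is the conditional relative entropy of all outputs from the product reference.
- $p_j[\,\cdot\,]$ is the posterior law of input $j$.
- $Y^{\setminus j}$ is the collection of outputs other than the $j$-th.
- $Y(t)$ keeps each output with probability $t$ and erases it otherwise.

**Lemma 5.** *For mixtures $D$ and $D'$, the following hold.*

1. $\mathbb D(Y|W)-\mathbb D(Y'|W)=\sum_j\mathbb E\,(D-D')\big(p_j[W,Y^{j-1},Y'^{\,N}_{j+1}]\big)$.
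2. $\frac{d}{dt}\mathbb D(Y(t)|W)=\sum_j\mathbb E\,D\big(p_j[W,Y(t)^{\setminus j}]\big)$, *and* $\mathbb D(Y(t)|W)\le t\,\mathbb D(Y|W)$.
3. *If $D'-D$ is convex and $\mu\ge1$, then* $\mu\mathbb D(Y|W)-\mathbb D(Y'|W)\le N\max_p(\mu D-D')(p)$.

**Lemma 6.** *Let $f$ be a computable, even, convex function on $\mathbb C$ with $f(0)=0$. For any prescribed accuracy, one can compute a finite sum $\sum_m\lambda_mk(\langle z,v_m\rangle)$ that is convex on the unit disk and uniformly that close to $f$ there. The $\lambda_m$ are rationals of either sign, and $v_m\in\mathbb Q(\sqrt{-3})$ with $|v_m|<1$.*

*Proof of both lemmas:* See Appendix C. ∎

### C. The channel

Fix a test, an integer $q\ge2$, and a positive rational square $\nu\le10^{-2}$. Put
$$\delta=\nu^2,\qquad \mu=1+\frac{\delta^2}{32},\qquad c=\frac{\delta^2}{40},\qquad\gamma=\frac{c^2\delta^4}{16},\qquad\beta=\nu^{-2}+9.$$
Let $\Omega$ be the set of sixth roots of unity, and let $\mathcal H$ be its convex hull.

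*Charts:* A chart is an array $\zeta=(\zeta_w)_{w\in\mathcal W}$ with entries in $[1:q]$. Its *label* is $\zeta_\emptyset$, and its *pattern* is $\Pi(\zeta)=\{w:\zeta_w=\zeta_\emptyset\}$. For $\alpha\in\mathcal S$, define
$$\tau_\alpha(\zeta)=(\zeta_w,\zeta_{\alpha w})_{|w|<\ell},\qquad\tau_{\alpha^{-1}}(\zeta)=(\zeta_{\alpha^{-1}w},\zeta_w)_{|w|<\ell}.$$
To each pair $(\alpha,\tau)$ with $\alpha\in\mathcal A$, assign a number $\chi(\alpha,\tau)\in\mathbb Q(\sqrt{-3})$ of modulus one. Such numbers are dense in the circle, so we may choose them with distinct arguments in $(0,\pi/6)$. Then $\mathrm{Re}\,\chi^6$ determines $(\alpha,\tau)$.

*Input:* A letter consists of a chart $\zeta$, some padding signs, and one *slot* $(A,B,S)$ for each $\alpha\in\mathcal A$, where
$$A=(1-\delta)\,\omega\,\chi(\alpha,\tau_\alpha(\zeta))+\delta\omega',\qquad B=\omega''\chi(\alpha^{-1},\tau_\alpha(\zeta)).\tag{3}$$
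The values $\omega,\omega',\omega''\in\Omega$ and $S\in\{\pm1\}$ are chosen freely in each slot. For a law of one slot, write
$$a=\mathbb EA,\quad b=\mathbb EB,\quad s=\mathbb ES,\quad r=\mathbb E[SB],\quad x=\frac{2b}\delta,\quad y=\frac{2a}{c\delta}.$$

*Basic mixtures:* With $v$ ranging over the three cube roots of unity, let
$$D_T=\frac13\sum_vk(\delta\langle a,v\rangle),\qquad D_E=\frac{\delta^2}3\sum_vk(\langle a,v\rangle).$$
The first is a weak observation that is always present. The second is a strong observation that is rarely present. The series for $k$ shows that $D_E-D_T$ is convex, and that
$$\gamma|y|^2\le D_T\le(1+\delta^2)\gamma|y|^2.\tag{4}$$

*Perturbations:* Let $\psi(z)=\mu\gamma(1-\nu)\big(\frac12|2z/\delta|^2+|2z/\delta|\big)$. Choose nonnegative rational combinations of probes $P,Q,P',Q',P''$ such that $P-Q$ and $P'-Q'$ are convex and, uniformly to within $\gamma\nu^2$,
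$$P-Q\approx\gamma\beta\,\mathrm{dist}(y,\mathcal H)^2,\qquad P'-Q'\approx\psi(r),\qquad P''\approx\gamma\beta|y-x|^2.\tag{5}$$
Lemma 6 supplies $P,Q$ as functions of $a$, and $P',Q'$ as functions of $r$. For $P''$, use the three probes $t\langle A-cB,v\rangle$ with small $t$. Put $F=P+P''$.

*Outputs:* Receiver $i$ observes each slot independently through the mixture $D_i$, where
$$\begin{aligned}D_4&=\eta D_T+\varepsilon Q,\\ D_3&=\eta D_T+\varepsilon F,\\ D_2&=\eta D_E+\mu\varepsilon F+(1+\varepsilon)k(s)/4+\varepsilon Q',\\ D_1&=(1+\varepsilon)\big[\eta D_E+\mu\varepsilon F+k(s)/4+\varepsilon P'\big].\end{aligned}\tag{6}$$
Here $1-\eta$ is $\varepsilon$ times the total weight of $F+Q$.

The rational $\varepsilon>0$ is chosen after the perturbations. It is so small that (6) defines mixtures, that $1-\eta\le\delta$, and that every per-slot term written $O(\varepsilon^2)$ below is at most $\varepsilon\gamma\nu^2$. Those terms are bounded explicitly by the total weights in (5), so this choice is effective.

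Receivers 1, 2 and 3 also see the label without noise. The weights are
$$\boldsymbol\mu=\Big(\frac1{1+\varepsilon},\ 1,\ \mu,\ \mu(1+\varepsilon)\Big).$$

*Padding:* Receiver 1 alone sees each padding sign, through a binary symmetric channel whose parameter depends on the chart and the slots. Labels and padding outputs are given uniform reference laws.

A padding sign seen with correlation $t$ adds $k(t)\in[0,\ln2]$ to the relative entropy given the input. So, with enough signs, we can choose rational correlations and a rational constant $C_1$ such that, for every input letter $X$,
$$\big|\mu_1\mathbb D(Y_1|X)-C_1-\rho\,\mathrm{acc}(\Pi(\zeta))\big|\le\rho\sqrt\nu,\qquad\text{where }\rho=\mu\varepsilon\gamma\nu^{3/2}.\tag{7}$$

All transition probabilities are rational. The BC is less noisy, because the following three differences are convex:
$$\begin{aligned}D_3-D_4&=\varepsilon(P-Q+P''),\\ D_2-D_3&=\eta(D_E-D_T)+(\mu-1)\varepsilon F+(1+\varepsilon)k(s)/4+\varepsilon Q',\\ D_1-D_2&=\varepsilon(\eta D_E+\mu\varepsilon F+\varepsilon P')+\varepsilon(P'-Q').\end{aligned}$$

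*Remark:* The weighted sum rate rewards dependence among the weak outputs, and the perturbations (5) charge for it. The best trade-off turns out to make nearly every $B$ a copy of the $A$ in another slot. By (3), such a copy certifies that two charts overlap correctly. A nearly optimal code thus arranges its $n$ channel uses into a permutation action, and (7) pays for the value of that action.

### D. Inner and outer bounds

Let $\Lambda=\max_{|a|\le1}(\mu D_T-D_E)$, and define the computable number
$$C_*=C_1+(\mu-\mu_1)\ln q+|\mathcal A|\Big(\eta\Lambda+\frac{\varepsilon\ln2}4+\frac{\mu\varepsilon\gamma\nu}2\Big).$$
Put $V(q,\nu)=(C_{\boldsymbol\mu}-C_*)/\rho$.

**Theorem 7.** *There is an absolute integer constant $\kappa_0$ such that*
$$V(q,\nu)\ge\mathrm{val}-|\mathcal W|/q-\kappa_0|\mathcal A|\sqrt\nu.$$

*Proof:* See Appendix D. ∎

**Theorem 8.** *For each test and each $q$,*
$$\limsup_{\nu\to0}V(q,\nu)\le\mathrm{val}+\frac{7(\ell+1)|\mathcal W|}{\ln q}.$$

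*Proof:* See Appendix E. ∎

*Proof of Theorem 3:* Theorems 7 and 8 give
$$\mathrm{val}=\inf_{q,\nu}\Big[V(q,\nu)+|\mathcal W|/q+\kappa_0|\mathcal A|\sqrt\nu\Big].$$
Computable upper bounds converging to $C_{\boldsymbol\mu}$ would therefore yield computable upper bounds converging to $\mathrm{val}$. Enumerating finite actions yields lower bounds converging to $\mathrm{val}$. Together these would contradict Theorem 4, which proves the second claim.

The $m$-fold product of a less noisy BC is less noisy and has weighted sum capacity $mC_{\boldsymbol\mu}$. Accuracy $1$ would therefore give every accuracy, which proves the first claim. ∎

## V. Conclusion

The less noisy order gives a single-letter capacity region for three receivers, and no computable description for four. With an eavesdropper, superposition coding already fails for two receivers, although a single degradation restores its optimality. Theorem 3 uses a trivial eavesdropper and unbounded alphabets. We have not decided whether the secrecy regions of less noisy channels with two or three receivers are computable.

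## Appendix A: Proof of Theorem 1

*Rate splitting:* Let $I_0=I(U;Y_2)$ and $I_1=I(X;Y_1|U)$. Split $M_1$ into a part $M_{1k}$ of rate $R_{1k}=\max\{R_1-I_1,0\}$ and a part $M_{1s}$ of rate at most $I_1$. By (2), $R_2+R_{1k}\le I_0$.

*Encoding and decoding:* Draw a random superposition codebook with cloud rate $I_0$ and satellite rate $I_1$. The cloud index consists of $M_2$, $M_{1k}$ and random bits. The satellite index consists of $M_{1s}$ and random bits. Now multiply all rates by $1-\tau$. Since $I(U;Y_1)\ge I_0$, successive decoding is reliable.

*Analysis of secrecy:* Fix the message, or pair of messages, to be protected. This leaves $N_0$ clouds with $N_1$ satellites each. The rate constraints and $I_1\ge I(X;Z|U)$ give, up to rounding,
$$\ln N_0\ge(1-\tau)nI(U;Z),\qquad\ln(N_0N_1)\ge(1-\tau)nI(X;Z).$$
The leakage is at most the conditional relative entropy of $Z^n$ from $p_Z^{\otimes n}$. By Jensen's inequality over the codewords not sent, its mean is at most
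$$\mathbb E\ln\Big(1+\frac{e^{\imath(U^n;Z^n)}}{N_0}+\frac{e^{\imath(X^n;Z^n)}}{N_0N_1}\Big)\le n\tau I(X;Z)+o(n),$$
where $\imath$ denotes information density. Letting $\tau\to0$ slowly proves achievability.

*Converse:* Define
$$G_1(X|U)=I(X;Y_1|U)-I(X;Y_2|U),\qquad G_2(X|U)=I(X;Y_2|U)-I(X;Z|U).$$
Both are averages of concave functions of the posterior of $X$. The right sides of (2) are
$$G_2(X)-G_2(X|U),\qquad G_2(X)+G_1(X|U),\qquad I(X;Y_2)+G_1(X|U).$$

Up to $o(n)$, Fano's inequality bounds $nR_2$, $H(M_1,M_2|Z^n)$ and $n(R_1+R_2)$ by the $n$-letter versions of these three expressions, with $U=M_2$. The second bound also uses $Y_1\succeq Z$ conditionally on $(M_1,M_2)$. The equivocation $H(M_1,M_2|Z^n)$ is at least $nR_1-o(n)$ under individual secrecy, and at least $n(R_1+R_2)-o(n)$ under joint secrecy.

By (1) and concavity, $G_2(X^n)\le\sum_iG_2(X_i)$. Also by (1),
$$G_2(X^n|M_2)=\sum_iG_2(X_i|U_i),\qquad G_1(X^n|M_2)=\sum_iG_1(X_i|U_i'),$$
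where $U_i=(M_2,Y_2^{i-1},Z_{i+1}^n)$ and $U_i'=(M_2,Y_2^{i-1},Y_{1,i+1}^n)$.

It suffices to prove either $G_1(X_i|U_i')\le G_1(X_i|U_i)$ or $G_2(X_i|U_i')\le G_2(X_i|U_i)$. The former lets us use $U_i$ throughout, and the latter $U_i'$. Only the channel marginals matter, so we may take the degradation to be physical.

- If $Z$ is degraded from $Y_1$, both inequalities follow from concavity.
- If $Y_2$ is degraded from $Y_1$, then $G_1(X_i|U)=I(X_i;Y_{1i}|Y_{2i})-I(U;Y_{1i}|Y_{2i})$. The last mutual information is at least as large for $U_i'$ as for $U_i$, because $Y_{1,i+1}^n\succeq Z_{i+1}^n$.
- If $Z$ is degraded from $Y_2$, the same argument applies to $G_2$.

A time-sharing variable completes the proof. ∎

## Appendix B: Proof of Theorem 2

The function $\delta^2k(t)-k(\delta t)$ is convex, so the BC is less noisy. Write $\Gamma(V|U)=I(V;Y_1|U)-I(V;Z|U)$. Then $G_1=G_2=\Gamma/2$. By symmetry and concavity, $\Gamma(X)\le C_s:=\delta^2\ln2-k(\delta)$.

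The first two right sides of (2) add up to $\Gamma(X)$. Hence the individual region of Theorem 1 satisfies $R_1+R_2\le C_s$, and the joint region satisfies $R_1+2R_2\le C_s$.

The first and fourth $(R_1,R_2)$ inequalities of [1, Theorem 10] add up to
$$R_1+R_2\le\Gamma(U)+\Gamma(V_1|U)+\Gamma(V_2|U).$$
The side condition of that theorem is equivalent to $I(V_1;V_2|U,Z)=0$. This gives $\Gamma(V_1|U)+\Gamma(V_2|U)\le\Gamma(V_1,V_2|U)$, so again $R_1+R_2\le C_s$.

Now apply Theorem 1 to two channel uses. Let $(X_1',X_2')$ equal $(+,+),(+,-),(-,+),(-,-)$ with probabilities $\frac3{25},\frac2{25},\frac2{25},\frac{18}{25}$. Let $U=(U_1,U_2)$ be independent fair signs, and put $X_i=U_iX_i'$. Then $(X_1,X_2)$ is uniform.

Denote the erasure outputs by $E_i$ and the binary symmetric outputs by $T_i$. The first two right sides of (2) now add up to $2C_s-\Xi/2$, where
$$\Xi=I(E_1;E_2|U)-2I(E_1;T_2|U)+I(T_1;T_2|U).$$
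As $\delta\to0$,
$$\frac{\Xi}{\delta^4}\to I(X_1';X_2')-\mathrm{Var}\,\mathbb E[X_2'|X_1']+\tfrac12\mathrm{Cov}(X_1',X_2')^2=\frac{39\ln3-58\ln2}{25}-\frac{68}{625}<-0.003.$$
The third inequality of (2) is inactive, since $R_2\le C_s<2k(\delta)=I(X^2;Z^2)$ for small $\delta$. Thus $R_1+R_2>C_s$ is achievable per channel use under individual secrecy, and $R_1+2R_2>C_s$ under joint secrecy. ∎

## Appendix C: Proofs of Lemmas 5 and 6

*Proof of Lemma 5:* By the chain rule, adding output $j$ to a collection $O$ of other outputs increases $\mathbb D$ by $\mathbb E D(p_j[W,O])$. Exchanging outputs one at a time gives part 1.

The relative entropy is affine in the probability of keeping each output, which gives the derivative in part 2. That derivative is nondecreasing in $t$ by Jensen's inequality, and the stated inequality follows.

For part 3, the function $D-D'$ is concave. Dropping $Y'^{\,N}_{j+1}$ from the posterior in part 1 therefore gives an upper bound. Now add $(\mu-1)\mathbb D(Y|W)=(\mu-1)\sum_j\mathbb E D(p_j[W,Y^{j-1}])$. ∎

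*Proof of Lemma 6:* Consider the $C^2$ closure, on the unit disk, of the sums in question. Differentiating $k(t\langle z,v\rangle)$ repeatedly at $t=0$ shows that it contains every $\langle z,v\rangle^{2m}$ with $m\ge1$. These span the even polynomials with no constant term. So the closure contains every smooth even function that vanishes at $0$.

Mollify $f$ symmetrically, subtract the value at $0$, and add a small multiple of $|z|^2$. A sufficiently good $C^2$ approximation of the result has a positive definite Hessian and is close to $f$. Both properties are strict inequalities on a compact set, so an exhaustive search finds such a sum and verifies them. ∎

## Appendix D: Proof of Theorem 7

Superposition coding over blocks and Fano's inequality give $C_{\boldsymbol\mu}=\sup\Sigma/n$, where
$$\Sigma=\sum_{i=1}^4\mu_iI(W_i;Y_i^n|W_{i+1}).$$
The supremum is over $n$ and all laws in which $W_5$ is constant, $W_1=(W_2,X^n)$, and $W_{i+1}$ is a function of $W_i$. Regrouping the terms,
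$$\Sigma=\mu_1\mathbb D(Y_1^n|X^n)+J_2+J_3+J_4-\mu_4\mathbb D(Y_4^n),\tag{8}$$
where $J_i=\mu_i\mathbb D(Y_i^n|W_i)-\mu_{i-1}\mathbb D(Y_{i-1}^n|W_i)$.

*A maximizer for $\Lambda$:* The averages over $v$ of $\langle a,v\rangle^2$ and $\langle a,v\rangle^4$ are $|a|^2/2$ and $3|a|^4/8$. The series for $k$ then gives
$$\frac{\delta^2|a|^2}{128}-\frac{|a|^4}{13}\le\frac{\mu D_T-D_E}{\delta^2}\le\frac{\delta^2|a|^2}{128}-\frac{|a|^4}{64}.$$
Hence a maximizer $a_*$ satisfies $c\le|a_*|^2\le\delta^2/2$. Every point of $a_*\Omega$ is also a maximizer and lies in $\delta\mathcal H$.

*Input distribution:* Fix an action on $[1:n]$. Draw independent uniform labels $L_1,\dots,L_n$, and give letter $i$ the chart $\zeta_w(i)=L_{iw}$. Then $\tau_\alpha(\zeta(i))=\tau_{\alpha^{-1}}(\zeta(i\alpha))$. The padding signs are independent and fair.

For $\alpha\in\mathcal S$, pair slot $(i,\alpha)$ with slot $(i\alpha,\alpha^{-1})$. Treat each pair independently as follows, calling its slots 1 and 2.

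1. Let $\phi_j$ be the number $\chi$ that appears in $A_j$ in (3), multiplied by an independent uniform element of $\Omega$.
2. Let $O_1,O_2$ be uniform on $a_*\Omega$. With probability $c(1-\delta)/|a_*|^2$ they are equal, and otherwise they are drawn independently.
3. Given $O_1,O_2$, draw independent $V_j\in\delta\Omega$ with mean $O_j$.
4. Set $A_j=(1-\delta)\phi_j+V_j$, $B_1=\phi_2$ and $B_2=\phi_1$. Let $S_1,S_2$ be independent fair signs.
5. Multiply $(A_2,B_2)$ by one more fair sign.

Let $W_4$ consist of the signs from step 5. Let $W_3$ add the labels and all the $O_j$. Let $W_2$ further add all the $S_j$.

The output law of a pair depends only on the first moments and cross-moments of $A,B,S,SB$ in its two slots. These do not depend on the labels. Hence $J_2+J_3+J_4$ equals the label contribution $n(\mu-\mu_1)\ln q$ plus a sum over pairs. Step 5 makes $\mathbb D(Y_4^n)=0$. All functions involved are even, so we may take its sign to be $+1$ when evaluating the $J_i$.

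For one pair, $\mathbb D(Y|W)$ is the sum of the two single-slot terms and the conditional mutual information between the two outputs. The latter is bilinear in the mixture weights. For a mixture $G$ at slot 1 and an output $Y$ at slot 2, it equals $\mathbb E G(p_1[W,Y])-\mathbb E G(p_1[W])$.

*Evaluation of $J_4$:* Given $W_4$, all means vanish. Suppose that a probe of $D_T$ in direction $v$ returns $\xi$ at slot 2. Then slot 1 has $x=y=(1-\delta)\xi v\in\mathcal H$, so $|F-Q|\le2\gamma\nu^2$ there. By (4), the pair contributes at least
$$\mu\varepsilon\gamma\big[(1-\delta)^2-4\nu^2\big]-O(\varepsilon^2).$$

*Evaluation of $J_3$:* Given $W_3$ or $W_2$, the variables $A_1,A_2$ are independent with means $O_1,O_2$, and $b=0$. A probe $t\langle A_2,v\rangle$ with result $\xi$ leaves $a$ unchanged at slot 1, and moves $x$ to
$$\frac{t(1-\delta)\xi v}{\delta(1+t\xi\langle O_2,v\rangle)}.$$
When slot 2 is observed through $D_T$, this gives $\mathbb E|x|^2\ge(1-\delta)^2$. When it is observed through $D_E$, it gives
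$$\mathbb E|x|^2\le(1-\delta)^2+\delta^2\le1,\qquad\mathbb E|x|\le\delta.\tag{9}$$
Given $W_3$, probes of $S$ and $SB$ return fair signs that are independent of the other slot. The single-slot terms add up to $2\eta\Lambda$. The only terms of order $\varepsilon$ in the mutual informations come from $P''$. The pair therefore contributes at least
$$2\eta\Lambda-2\mu\varepsilon\gamma\big[\beta\delta^2+4\nu^2\big]-O(\varepsilon^2).$$

*Evaluation of $J_2$:* Given $W_2$, we have $|s|=1$ and $r=\pm b$. The single-slot terms add up to $(\varepsilon\ln2)/2$. The terms of order $\varepsilon$ in the mutual informations give $-2\varepsilon\,\mathbb E(P'-Q')$, evaluated after the other slot is observed through $D_E$. By (9), the pair contributes at least
$$\frac{\varepsilon\ln2}2-2\mu\varepsilon\gamma\big[(1-\nu)(\tfrac12+\delta)+\nu^2\big]-O(\varepsilon^2).$$

*Achievable weighted sum rate:* Since $\delta=\nu^2$ and $\beta\delta^2=O(\nu^2)$, each slot contributes at least
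$$\eta\Lambda+\frac{\varepsilon\ln2}4+\mu\varepsilon\gamma\Big[\frac\nu2-O(\nu^2)\Big],$$
with an absolute constant. Also, $\Pi(\zeta(i))=\{w:iw=i\}$ except with probability at most $|\mathcal W|/q$. Substituting into (8), using (7), and taking the supremum over actions proves the theorem. ∎

## Appendix E: Proof of Theorem 8

Fix any $n$ and any law in (8), and write $W=W_4$. Index the $N=n|\mathcal A|$ slots by $j$, and denote the labels by $L^n$. Let $T$ and $E$ be the outputs of all slots under $\eta D_T$ and $\eta D_E$. For each slot, define
$$x_j=\tfrac2\delta\mathbb E[B_j|W,T^{\setminus j}],\qquad y_j=\tfrac2{c\delta}\mathbb E[A_j|W,T^{\setminus j}],\qquad x_j^E=\tfrac2\delta\mathbb E[B_j|W,E^{\setminus j}].$$
Put
$$d_j^2=\mathbb E\big[|x_j-y_j|^2+\mathrm{dist}(y_j,\mathcal H)^2\big],\qquad\Delta=n\ln q-H(L^n|W,T).$$
All estimates below are uniform in $n$ and in the law.

### Step 1: Bounds on the three terms

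For $J_3$ and $J_2$, apply the chain rule with the labels first, so that the slot terms are conditioned on $L^n$.

Since $\mu D_3-D_2\le\eta\Lambda$, part 3 of Lemma 5 gives
$$J_3\le n(\mu-1)\ln q+N\eta\Lambda.\tag{10}$$

For $J_2$, discard the padding outputs. Use part 2 of Lemma 5 to replace $\mu_1$ times the relative entropy of the mixture $D_1$ by the relative entropy of the mixture $\mu_1D_1$. Then apply part 1 to
$$D_2-\mu_1D_1=\varepsilon\big[k(s)/4-(P'-Q')\big].$$
We have $|b-\mathrm{sign}(s)\,r|\le1-|s|$ and $k(s)\le|s|\ln2$. Also, $\psi$ is even and has Lipschitz constant less than $(\ln2)/4$ on the unit disk. Hence
$$k(s)/4-\psi(r)\le(\ln2)/4-\psi(b).$$
The side information in part 1 determines $(W,E^{\setminus j})$. By Jensen's inequality,
$$J_2\le n(1-\mu_1)\ln q+N\varepsilon\Big(\frac{\ln2}4+\gamma\nu^2\Big)-\mu\varepsilon\gamma(1-\nu)\sum_j\Big(\tfrac12\|x_j^E\|^2+\mathbb E|x_j^E|\Big).\tag{11}$$

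Finally,
$$\begin{aligned}\frac{J_4}\mu&=\varepsilon\mathbb D(Y_4^n|W)-\big[\mathbb D(Y_3^n|W)-\mathbb D(Y_4^n|W)\big]\\&\overset{(a)}\le\varepsilon\mathbb D(T|W)+N\,O(\varepsilon^2)-\varepsilon\gamma\sum_j(\beta d_j^2-2\nu^2)-\Delta\\&\overset{(b)}\le\varepsilon\gamma\sum_j\Big[(1+\delta^2)\int_0^1\big\|\mathbb E[y_j|W,T(t)^{\setminus j}]\big\|^2dt-\beta d_j^2+3\nu^2\Big]-\Delta,\end{aligned}\tag{12}$$
where $(b)$ follows from part 2 of Lemma 5 and (4), and $(a)$ uses three facts:

- Each probe of $Q$ that is applied adds at most $\ln2$ to the relative entropy.
- Given the slot outputs of receiver 3, the labels add at least $\Delta$.
- Part 1 of Lemma 5 applies to the slot outputs. Its side information determines $(W,T^{\setminus j})$, and $D_3-D_4$ is convex.

Define
$$\Phi_j=(1+\delta^2)\int_0^1\big\|\mathbb E[y_j|W,T(t)^{\setminus j}]\big\|^2dt-\beta d_j^2-(1-\nu)\Big(\tfrac12\|x_j^E\|^2+\mathbb E|x_j^E|\Big).$$

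### Step 2: An inequality for one slot

Let $g_j$ be the nearest point of $\mathcal H$ to $x_j$. Given $(W,X^n)$, the outputs $T_l$ are independent, so $g_j$ has an Efron–Stein decomposition in them. Let $m_{0,j}$, $m_{1,j}$ and $m_{2,j}$ be the squared norms of its parts of degree $0$, degree $1$ and degree at least $2$, averaged over $(W,X^n)$.

**Lemma 9.** $\Phi_j\le\frac\nu2m_{1,j}-d_j^2+38\nu^2$.

*Proof:* Drop the index $j$, and write $T,E$ for $T^{\setminus j},E^{\setminus j}$. Put $m=\|g\|^2=m_0+m_1+m_2\le1$. Projection onto $\mathcal H$ is a contraction, so $\|x-g\|\le2d$ and $\|y-g\|\le2d$.

A component of degree $h$ survives conditioning on $(W,X^n)$ and the kept outputs with probability $t^h$. Conditioning on less can only reduce the norm. So the first term of $\Phi$ is at most
$$m_0+\frac{m_1}2+\frac{m_2}3+\delta^2+8d+8d^2.\tag{13}$$

Next, every function $G$ of $(W,X^n)$ satisfies
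$$\|\mathbb E[G|W,T]\|^2\le\|\mathbb E[G|W,E]\|^2.\tag{14}$$
To see this, exchange one output at a time. Under any conditioning, a probe in direction $v$ increases the squared norm by $\frac{\eta\delta^2}3|\mathrm{Cov}(G,\langle A,v\rangle)|^2$, divided by $1-\delta^2\langle a,v\rangle^2$ for $T$ and by $1-\langle a,v\rangle^2$ for $E$.

Apply (14) to $G=2B/\delta+f$, where $f=\mathbb E[g|W,X^n]$. Since $|f|\le1$ and $\|f\|^2=m_0$, the right side is at most $\|x^E\|^2+2\mathbb E|x^E|+m_0$.

For the left side, put $f_T=\mathbb E[f|W,T]$. Then $\mathbb E\langle g,f_T\rangle=\mathbb E\langle g,f\rangle=m_0$, and hence $\|f_T\|\ge m_0$. The left side is
$$\|x+f_T\|^2\ge\|g+f_T\|^2-8d\ge m+2m_0+m_0^2-8d.$$
Consequently,
$$\|x^E\|^2+2\mathbb E|x^E|\ge m+m_0+m_0^2-8d.\tag{15}$$

Combining (13) and (15),
$$\Phi\le\frac\nu2m_1-d^2+\Big(\nu m_0-\frac{1-\nu}2m_0^2\Big)-\Big(\frac16-\frac\nu2\Big)m_2+\Big(12d-\frac{d^2}{\nu^2}\Big)+\delta^2.$$
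The first parenthesis is at most $\nu^2$, the last is at most $36\nu^2$, and $\delta^2\le\nu^2$. ∎

Substituting (7), (10)–(12) and Lemma 9 into (8) gives
$$\frac{\Sigma/n-C_*}\rho\le\frac1n\sum_i\mathbb E\,\mathrm{acc}(\Pi(\zeta(i)))-\frac{\sum_j(1-m_{1,j}+d_j^2)}{2n\sqrt\nu}-\frac\Delta n+O(|\mathcal A|\sqrt\nu).\tag{16}$$
Since $\mathrm{val}\ge0$, we may assume that the left side is nonnegative. For small $\nu$, it follows that
$$\sum_j(1-m_{1,j}+d_j^2)\le4n\sqrt\nu,\qquad\Delta\le2n.\tag{17}$$
It remains to bound the first term on the right of (16).

### Step 3: Almost every $B$ is a copy

**Lemma 10.** *Let $\theta_l\in\Omega\cup\{0\}$ be finitely many independent variables, each within $\kappa$ of the uniform law on $\Omega$ in total variation. Let $h_l(\theta_l)$ be centered, and suppose that $|h_l(\theta)-u_l\theta-u_l'\bar\theta|\le\kappa$ for all $\theta$, where $|u_l|,|u_l'|\le1$. If $\mathbb E\,\mathrm{dist}(\sum_lh_l,\Omega)^2\le\kappa$, then some $u_l$ or $u_l'$ is within $o(1)$ of $\Omega$. Here $o(1)\to0$ as $\kappa\to0$, uniformly in the number of terms.*

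*Proof:* Put $h=\sum_lh_l$. Then $\mathbb E\big||h|^2-1\big|=o(1)$. The summands are bounded, so Rosenthal's inequality gives $\mathbb E|h|^8=O(1)$. By Hölder's inequality, $\mathrm{Var}|h|^2=o(1)$.

Let $\Gamma_l$ be the real $2\times2$ covariance matrix of $h_l$. By independence,
$$\mathrm{Var}|h|^2=\sum_l\mathrm{Var}|h_l|^2+2\sum_{l\ne l'}\mathrm{tr}(\Gamma_l\Gamma_{l'}),\tag{18}$$
and every term is nonnegative. We have $\sum_l\mathrm{tr}\,\Gamma_l=1+o(1)$, so $\mathrm{tr}\big((\sum_l\Gamma_l)^2\big)\ge\frac12-o(1)$. By (18), $\sum_l(\mathrm{tr}\,\Gamma_l)^2\ge\frac12-o(1)$. Hence some $l$ has $\mathrm{tr}\,\Gamma_l\ge\frac12-o(1)$.

For this $l$, $\mathrm{Var}|h_l|^2=2|u_lu_l'|^2+o(1)$, so one of $u_l,u_l'$ is $o(1)$. Then both eigenvalues of $\Gamma_l$ are at least $\frac14-o(1)$. Now (18) forces $\sum_{l'\ne l}\mathrm{tr}\,\Gamma_{l'}=o(1)$. Thus $h$ is within $o(1)$ of $u_l\theta_l$ or of $u_l'\bar\theta_l$ in $L^2$, and the claim follows. ∎

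Let $x_j^{(1)}$ be the degree-one part of $x_j$. Then $\|x_j^{(1)}-g_j\|\le2d_j+\sqrt{1-m_{1,j}}$. Every $z\in\mathcal H$ satisfies $\mathrm{dist}(z,\Omega)^2\le1-|z|^2$, as one sees by writing $z$ as an average of vertices. By (17), the average over $j$ of $\mathbb E\,\mathrm{dist}(x_j^{(1)},\Omega)^2$ is therefore $O(\sqrt\nu)$.

Encode $T_l$ as $\theta_l=\xi v\in\Omega$, or as $0$ if it is an erasure. Its likelihood is proportional to $1+\delta\langle A_l,\theta_l\rangle$. For $l\ne j$, let $\mathcal F$ denote $W$ together with all outputs of $T$ except $T_j$ and $T_l$. Bayes' rule gives
$$x_j=\tfrac2\delta\mathbb E[B_j|\mathcal F]+\frac{u_{jl}\theta_l+u_{jl}'\bar\theta_l}{1+\delta\langle\mathbb E[A_l|\mathcal F],\theta_l\rangle}.$$
Here $u_{jl}=\mathbb E[B_j\bar A_l|\mathcal F]-\mathbb E[B_j|\mathcal F]\,\mathbb E[\bar A_l|\mathcal F]$, and $u_{jl}'$ is the same with $A_l$ in place of $\bar A_l$. Both have modulus at most one.

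Given $(W,X^n)$, the variable $\theta_l$ is independent of $\mathcal F$. So the $l$-th summand of $x_j^{(1)}$ is
$$\mathbb E[u_{jl}|W,X^n]\,\theta_l+\mathbb E[u_{jl}'|W,X^n]\,\bar\theta_l+O(\delta).$$

From now on, $j$ is a uniformly random slot, and $o(1)$ refers to $\nu\to0$ with the test and $q$ fixed. By Markov's inequality and Lemma 10, with probability $1-o(1)$ one of these conditional means is within $o(1)$ of some $\omega\in\Omega$.

A variable in the unit disk whose mean is near $\omega$ is itself near $\omega$ with high probability. So, with probability $1-o(1)$, there are $l$ and $\omega$ with $u_{jl}=\omega+o(1)$ or $u_{jl}'=\omega+o(1)$.

In the first case, Cauchy–Schwarz gives $\mathbb E[B_j|\mathcal F]=o(1)$, and then $\mathbb E[|B_j-\omega A_l|^2\mid\mathcal F]=o(1)$. In the second case, the same holds with $\bar A_l$. Conditioning also on $T_j$ and $T_l$ multiplies posterior probabilities by at most $2$. In both cases, therefore,
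$$\mathbb E\big[\,|\mathrm{Re}\,B_j^6-\mathrm{Re}\,A_l^6|\ \big|\ W,T\big]=o(1).$$
The finitely many values $\mathrm{Re}\,\chi^6$ are distinct and do not depend on $\nu$. By (3), the pairs $(\alpha,\tau)$ encoded in $B_j$ and in $A_l$ agree with posterior probability $1-o(1)$. We conclude that $\mathbb E\,\epsilon_0=o(1)$, where
$$\epsilon_0=\frac1n\sum_{\alpha\in\mathcal S}\sum_i\min_{i'}\Pr\big[\tau_\alpha(\zeta(i))\ne\tau_{\alpha^{-1}}(\zeta(i'))\ \big|\ W,T\big].\tag{19}$$

### Step 4: Extraction of a permutation action

Fix a value of $(W,T)$ and work under the posterior law. Put $\Delta'=n\ln q-H(L^n)$ and $\epsilon_1=(3\Delta'/n+1)/\ln q$. By (17), $\mathbb E\,\epsilon_1\le7/\ln q$.

Every permutation $\pi$ of $[1:n]$ satisfies
$$\frac1n\sum_{i:\,\pi(i)\ne i}\Pr[L_i=L_{\pi(i)}]\le\epsilon_1.\tag{20}$$
Indeed, split the non-fixed points into three classes so that $i$ and $\pi(i)$ never share a class. For each class $\mathcal I$, Fano's inequality gives
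$$H(L^n)\le(n-|\mathcal I|)\ln q+\sum_{i\in\mathcal I}H(L_i|L_{\pi(i)})\le n\ln q+|\mathcal I|\ln2-\ln q\sum_{i\in\mathcal I}\Pr[L_i=L_{\pi(i)}].$$
Summing over the three classes proves (20).

Let $f_\alpha(i)$ attain the minimum in (19). If the equality tested there holds, then $L_i=\zeta_{\alpha^{-1}}(f_\alpha(i))$. So two points in the same fiber of $f_\alpha$ have equal labels, unless one of their equalities fails.

Apply (20) to a permutation that cycles each fiber. It shows that at most $n(\epsilon_1+2\epsilon_0)$ points lie in fibers with more than one element. Changing $f_\alpha$ at those points turns it into a permutation, and these permutations define an action.

For uniform $i$, the equality $\tau_\alpha(\zeta(i))=\tau_{\alpha^{-1}}(\zeta(i\alpha))$ now fails with probability at most $\epsilon_2=\epsilon_1+3\epsilon_0$. By the definition of $\tau$, it follows that for every $\alpha\in\mathcal A$ and $|w|<\ell$,
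$$\Pr[\zeta_{\alpha w}(i)\ne\zeta_w(i\alpha)]\le\epsilon_2.$$
Induction on the length of $w$ gives $\Pr[\zeta_w(i)\ne L_{iw}]\le\ell\epsilon_2$ for all $w\in\mathcal W$. Applying (20) to each permutation $i\mapsto iw$, we obtain
$$\Pr\big[\Pi(\zeta(i))\ne\{w:iw=i\}\big]\le(\ell+1)|\mathcal W|\epsilon_2.$$

The action has value at most $\mathrm{val}$. Averaging over $(W,T)$,
$$\frac1n\sum_i\mathbb E\,\mathrm{acc}(\Pi(\zeta(i)))\le\mathrm{val}+\frac{7(\ell+1)|\mathcal W|}{\ln q}+o(1).$$
Together with (16), this proves the theorem. ∎
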